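\documentclass{amsart}
\usepackage{geometry,amssymb,amsmath,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\calC}{\mathcal C}
\newcommand{\calK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\diff}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Parabolic fractional obstacle problem]{Time regularity at and beyond the exponent $1/s$ in the parabolic obstacle problem for the integral fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Figalli, Ros-Oton and Serra proved that solutions of the parabolic obstacle problem for $(-\Delta)^s$ in $\rn$ are $C^{1/s-\eps}$ in time when $s>(\sqrt5-1)/2$, and they expected this to be almost optimal. We settle the question. For $n\ge2$, no exponent above $1/s$ admits an estimate in terms of norms of the obstacle. Nevertheless, every solution is locally $C^{1/s}$ in time, and it is $C^{1/s+\delta}$ with $\delta=\delta(n,s)>0$ unless $s=3/4$. For $s=3/4$ the exponent $4/3$ is optimal in every dimension. For $n=1$ and $s\ge3/4$ the optimal exponent is $2-1/(2s)$.
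\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

The aim of this work is to decide whether the best known time regularity for the parabolic fractional obstacle problem is sharp. The solution of this problem is the value of an optimal stopping problem with finite horizon for a stable L\'evy process. It is the model for the price of an American option on assets with jumps \cite{CF,CT}.

Let us state the problem. Given $n\ge1$, $s\in(0,1)$ and an obstacle $\chi\in C^4_b(\rn)$, that is, a function with bounded continuous derivatives up to order four, we look for a bounded $u$ such that
\begin{equation}\label{eq:obstacle}
\min\{\lambda,\,u-\chi\}=0\ \text{ in }\rn\times(0,\infty),\qquad \lambda:=\partial_tu+(-\Delta)^su,\qquad u(\cdot,0)=\chi .
\end{equation}
Here
\[
(-\Delta)^sg(x)=C(n,s)\,\text{p.v.}\int_{\rn}\frac{g(x)-g(y)}{|x-y|^{n+2s}}\diff y
\]
is the operator with symbol $|\xi|^{2s}$. We say that $u$ is $C^{1,\beta}$ \emph{in time} if for each compact $\calK\subset\rn\times(0,\infty)$ there is $M$ with
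\[
|\partial_tu(x,t)-\partial_tu(x,t')|\le M|t-t'|^\beta\qquad\forall\,(x,t),(x,t')\in\calK .
\]

The optimal regularity in space is $C^{1,s}$; see \cite{CSS,Sil} for the stationary problem and \cite{CF} for \eqref{eq:obstacle}. The regularity in time depends on $s$ in a less obvious way. For $s<1/2$ solutions are $C^{1,1}$ \cite{RT}, and for $s=1/2$ they are $C^{1,1/2}$ \cite{FRS}. For $s>1/2$, Caffarelli and Figalli \cite{CF} obtained every $\beta<(1-s)/(2s)$, and the regular part of the free boundary was studied in \cite{BFR}; see also \cite{ACM18,ACM26} for related time dependent problems. The strongest result in this range is due to Figalli, Ros-Oton and Serra \cite{FRS}. With $s_*=(\sqrt5-1)/2$, it gives
\[
\beta=s\ \text{ if }\ \tfrac12<s<s_*,\qquad\text{every }\beta<\tfrac1s-1\ \text{ if }\ s_*\le s<1 .
\]
They observe that $\beta=s$ cannot be improved, and state that they expect their estimate for $s>s_*$ to be almost optimal.

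We show that the answer is different for a priori estimates and for individual solutions.
\begin{enumerate}[$\bullet$]
\item If $n\ge2$, or if $s<3/4$, no estimate with $\beta>1/s-1$ holds with a constant controlled by norms of $\chi$ (Theorem~\ref{thm:noestimate}). In this sense the expectation is correct.
\item Every solution is $C^{1,\beta}$ in time with $\beta=\min\{s,\,1/s-1+\delta_*\}$, where $\delta_*=\delta_*(n,s)\ge0$ is positive for all $s\ne3/4$ (Theorem~\ref{thm:main}). In particular the optimal exponent $\beta=s$ persists on an interval beyond $s_*$.
\item If $s\ge3/4$, a smooth obstacle rules out every $\beta>1-1/(2s)$, and for $n=1$ all solutions reach this exponent (Theorem~\ref{thm:sharp}).
\end{enumerate}
Thus $s=3/4$ is the only order in $(s_*,1)$ for which $C^{1/s}$ is the optimal time regularity of solutions.

One of our tools is the nonlocal localization used by Borthagaray, Nochetto and Salgado \cite{BNS} for the stationary problem in a bounded domain. There a cutoff turns the far field into a smooth forcing term, no extension is involved, and linear theory takes over wherever there is no contact. We use such cutoffs at a fixed time. Our argument rests on a local representation of $u-\chi$ as a potential of order $2s$ of $\lambda$, plus a potential of order $4s$ of a nonnegative measure, plus a regular function. Above a certain scale the coincidence set is about to disappear, and the first potential is negligible. The second one makes the averaged Laplacian of $u-\chi$ monotone with respect to the scale. Precisely when $s>3/4$, it does the same, strictly, for the Laplacian along every hyperplane. These monotonicity properties are the source of the gain.

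Some other ingredients have precedents. Lemma~\ref{lem:comparison} is a version of the touching argument used to find directions of monotonicity in \cite{BFR,CRS,RT}. The subharmonicity of $(-\Delta)^su$ for the operator $(-\Delta)^{1-s}$ was exploited in \cite{CF,Sil}. Averaged Hessians are followed across scales, for second order problems, in \cite{ALS}. We must also point out what is left open. We do not find the best value of $\delta_*$ in general, our constant at $\beta=1/s-1$ depends on the solution, and we do not treat the anisotropic kernels covered by \cite{FRS}.

Section~\ref{sec:notation} fixes notation and collects facts about the linear problem and about \eqref{eq:obstacle}. Section~\ref{sec:regularity} proves the regularity theorem. Section~\ref{sec:sharp} treats the case $n=1$ and constructs the examples.

\section{Notation and preliminaries}
\label{sec:notation}

From now on $s\in(1/2,1)$, and
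\[
\gamma=2-2s,\qquad L=(-\Delta)^s,\qquad L'=(-\Delta)^{1-s},\qquad \langle g\rangle=\int_{\rn}\frac{g(y)}{(1+|y|)^{n+2s}}\diff y .
\]
The letters $C,c$ denote positive \emph{universal} constants, which depend only on $n$ and $s$. We write $\calC_r=B_{2r}\times[-r^{2s},0]$, and fix $\eta\in C_0^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ in $B_1$. The Riesz potential $(-\Delta)^{-\sigma/2}$, $0<\sigma<n$, is denoted by $I_\sigma$. The kernel of $P_t=e^{-tL}$ satisfies \cite{BG}
\begin{equation}\label{eq:heat}
p_t(y)\approx t\,(t^{1/2s}+|y|)^{-n-2s},
\end{equation}
and the analogous bound holds for every power of $-\Delta$ in $(0,1)$.

If $\zeta$ is a cutoff that equals one in a ball, then in that ball
\begin{equation}\label{eq:localization}
(-\Delta)^\sigma(\zeta g)(x)=(-\Delta)^\sigma g(x)+C(n,\sigma)\int_{\rn}\frac{(1-\zeta(y))g(y)}{|x-y|^{n+2\sigma}}\diff y ,
\end{equation}
and the last term is smooth. This is the identity behind \cite[Section 3]{BNS}. We use two standard interior regularity results. If $Lg$ is smooth in a ball, so is $g$, with interior bounds in terms of $Lg$ and $\langle|g|\rangle$. A bounded H\"older continuous distributional solution of $\partial_tZ+LZ=F$ in an open set, with $F$ H\"older continuous, is classical there \cite{FR}.

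\subsection{The linear problem}

In the first lemma the far field acts as a forcing term with a favorable sign.

\begin{lemma}[localized comparison]\label{lem:comparison}
There is a universal $A_0$ with the following property. Let $Z\ge-1$ be bounded and continuous in $\rn\times[-1,0]$. Assume that $\partial_tZ+LZ\ge-1$ classically at the points of $B_2\times(-1,0]$ where $Z<0$, and that $\langle Z(\cdot,t)\rangle\ge A_0$ for all $t$. Then $Z(\cdot,0)\ge0$ in $B_1$.
\end{lemma}
\begin{proof}
Suppose $Z(x_1,0)<0$ with $x_1\in B_1$, and let $\psi=1-\eta(2(x-x_1))-t\ge0$. Then $Z+\psi$ has a negative global minimum at a point of $B_2\times(-1,0]$. At that point $Z<0$, $\partial_t(Z+\psi)\le0$ and
\[
L(Z+\psi)\le-c\,\langle Z+\psi-\min(Z+\psi)\rangle\le-cA_0 .
\]
Since $(\partial_t+L)(Z+\psi)\ge-C$ there, this is impossible for large $A_0$.
\end{proof}

The next two lemmas are of a classical type; we include their short proofs.

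\begin{lemma}[local boundedness]\label{lem:bounded}
Let $Z$ be bounded and continuous in $\rn\times[-1,0]$, with $\partial_tZ+LZ\le0$ classically at the points of $B_1\times(-1,0]$ where $Z>0$. Then $Z(0,0)\le C\sup_t\langle Z_+(\cdot,t)\rangle$.
\end{lemma}
\begin{proof}
Let $\psi=(1+t-|x|^2)_+$, and let $\psi_0,Z_0$ be the values of $\psi,Z$ at a positive maximum of $\psi^nZ$. At that point $Z_0(\psi_0/\psi)^n$ touches $Z$ from above. Splitting $L$ at the radius $\rho=\theta\psi_0$, with $\theta\le1/8$, gives
\[
0\ge-nZ_0\psi_0^{-1}-CZ_0\psi_0^{-2}\rho^{\gamma}+cZ_0\rho^{-2s}-C\rho^{-n-2s}\langle Z_+\rangle .
\]
For a small universal $\theta$ the third term absorbs the first two, whence $\psi_0^nZ_0\le C\langle Z_+\rangle$.
\end{proof}

\begin{lemma}[exterior ball]\label{lem:ball}
Let $g$ be continuous, with $\|g\|_{L^1(\rn)}\le1$ and $L'g\le1$ in $B_3$. Assume that $g\le0$ in a ball $B^*$ that meets $B_1$ and has radius in $[3,4]$. Then $g\le C\dist(\cdot,B^*)^{1-s}$ in $B_1$.
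\end{lemma}
\begin{proof}
For $x\in B_2$ and $\rho\in(1/2,1)$, the value $g(x)$ exceeds the Poisson integral of $g$ for $B_\rho(x)$ by at most $C$; see \cite{Landkof}. Averaging in $\rho$ gives a bounded kernel, so $g\le C$ in $B_2$. Moreover $L'(g1_{B_2})\le C$ in $B_{3/2}$. As in \cite{RS}, we use the Kelvin transform $\Psi_0=|x|^{-n}(|x|^2-1)_+^{1-s}$ of $(1-|x|^2)_+^{1-s}$, which satisfies $L'\Psi_0=c|x|^{-n-\gamma}$ outside $\overline{B_1}$. Let $\Psi$ be its translate and dilate adapted to $B^*$, and let $\zeta\in C_0^\infty(B_{3/2})$ be a cutoff equal to one in $B_1$. The maximum principle in $B_{3/2}\setminus\overline{B^*}$ gives $g1_{B_2}\le C(1-\zeta)+C'\Psi$ for a large universal $C'$.
\end{proof}

\subsection{The parabolic obstacle problem: known results and first consequences}

We set
\[
w=u-\chi,\qquad v=\partial_tu,\qquad f=-L\chi\in C^2_b(\rn),\qquad \Lambda=\{(x,t):t>0,\ w(x,t)=0\},
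\]
so that $\partial_tw+Lw=f+\lambda$.

\begin{proposition}[basic regularity]\label{prop:known}
Problem \eqref{eq:obstacle} obeys the comparison principle and has a unique bounded continuous viscosity solution, which is Lipschitz and nondecreasing in $t$. On each strip $\rn\times[t_1,t_2]$ with $t_1>0$, the functions $v$ and $Lu$ are bounded and H\"older continuous, with exponent $1-s$ in $x$. In particular $u(\cdot,t)\in C^{1,s}(\rn)$ and \eqref{eq:obstacle} holds pointwise. Finally, $u+\frac12C_0(|x|^2+t^2)$ is convex for $C_0=C\|\chi\|_{C^4}$.
\end{proposition}
\begin{proof}
See \cite{CF}, and \cite{BFR} for the semiconvexity. The form of $C_0$ can be checked as follows. Extend $u$ by $\chi+tf$ for $t<0$, and note that $w\ge(tf)_+-C_0t^2$ for $t\ge0$, since $u\ge\max\{\chi,P_t\chi\}$. Hence, for $\xi\in\rn$ and $h>0$,
\[
\tfrac12\big[u(x+\xi,t+h)+u(x-\xi,t-h)\big]+C\|\chi\|_{C^4}\big(|\xi|^2+h^2+h\min\{t,h\}\big)
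\]
is a supersolution lying above $\chi$ for $t\ge0$. It therefore lies above $u$.
\end{proof}

\begin{lemma}[time derivative]\label{lem:v}
The function $\lambda$ is nonincreasing in $t$, $0\le\lambda\le\|f\|_{L^\infty}$, and $v=|\nabla w|=0$ on $\Lambda$. For $t,\tau>0$,
\begin{equation}\label{eq:sub}
v(\cdot,t)-C_0\tau\le v(\cdot,t+\tau)\le P_\tau v(\cdot,t),\qquad Lv(\cdot,t)\le C_0 ,
\end{equation}
the latter in the sense of distributions. Either $v\equiv0$, or $v(\cdot,t)\not\equiv0$ for every $t>0$.
\end{lemma}
\begin{proof}
The points of $\Lambda$ are minima of the $C^1$ function $w$. If $\lambda(x,t)>0$, then for $t'\le t$ we have $(x,t')\in\Lambda$ and
\[
\lambda(x,t')=-f(x)-C(n,s)\int w(y,t')|x-y|^{-n-2s}\diff y .
\]
This proves the claims about $\lambda$. It follows that $u(\cdot,t+h)-u(\cdot,t)$ is a subsolution of $\partial_t+L$, which gives the upper bound in \eqref{eq:sub}. The lower bound is semiconvexity, and the two together give $Lv\le C_0$.

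Suppose $v(\cdot,t_1)>0$ in a ball $B$. By \eqref{eq:sub}, $v(\cdot,t)\not\equiv0$ for $t<t_1$. Take $0\le\zeta\in C_0^\infty(B)$, $\zeta\not\equiv0$. Since $L\zeta<0$ where $\zeta=0$, we have $L\zeta\le C_\zeta\zeta$. As $\lambda=0$ in $B\times[t_1,\infty)$, the derivative of $\int v\zeta$ equals $-\int vL\zeta\ge-C_\zeta\int v\zeta$ for $t\ge t_1$. So $\int v\zeta$ stays positive.
\end{proof}

We will repeatedly translate a point $(x_0,t_0)$ with $t_0\ge5$ to the origin. After doing so, $u_0,w_0,v_0,\lambda_0$ denote the functions at time zero, and
\[
V(r)=P_{r^{2s}}v_0(0),\qquad m(r)=r^{-\gamma}V(r).
\]
From \eqref{eq:heat} and \eqref{eq:sub} we obtain, for $0<r\le\rho\le1$,
\begin{align}
v(x,t)&\le C(1+|x|/r)^{n+2s}\big(V(r)+C_0r^{2s}\big) &&\text{if } |t|\le r^{2s},\label{eq:Vsup}\\
V(r)&\le C\langle v(r\,\cdot,t)\rangle &&\text{if } -r^{2s}\le t\le0,\label{eq:Vpast}\\
V(r)&\ge c\,(r/\rho)^{2s}V(\rho).\label{eq:Vdoubling}
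\end{align}
For \eqref{eq:Vsup} use $v(\cdot,t)\le P_{r^{2s}}v_0+2C_0r^{2s}$, and for \eqref{eq:Vpast} use $v_0\le P_{|t|}v(\cdot,t)$.

\begin{lemma}[thin coincidence sets]\label{lem:thin}
Let $j\in\{1,2\}$, $b_1=2s-1$ and $b_2=0$. Let $r,\theta\in(0,1)$, and suppose that $\Lambda\cap\calC_r$ lies within distance $\theta r/4$ of a linear subspace of $\rn$ of codimension $j$. Then
\[
V(\theta r)\ge c_1\theta^{b_j}V(r)
\]
with a universal $c_1\in(0,1)$.
\end{lemma}
\begin{proof}
By scaling take $r=1$, and assume $V(1)>0$. Let $x'\in\R^j$ be the component of $x$ normal to the subspace, and put
\[
\Psi=\eta(x/3)\big(|x'|^{2s-1}-(\theta/4)^{2s-1}\big)\quad(j=1),\qquad
\Psi=\big(1-(\theta/4)^\gamma|x'|^{-\gamma}\big)_+\quad(j=2).
\]
Since $L|x'|^{2s-j}=0$ for $x'\ne0$, we have $L\Psi\le C$ in $B_2\cap\{\Psi>0\}$. Also $\Psi\le C$ everywhere, and $\Psi\le0$ on $\Lambda\cap\calC_1$. By \eqref{eq:Vpast}, Lemma~\ref{lem:comparison} (localized comparison) applies to $Z=Cv/V(1)-c\Psi$. Thus $v_0\ge c\,\theta^{b_j}V(1)$ in $B_\theta\cap\{|x'|>\theta/2\}$, and \eqref{eq:heat} concludes.
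\end{proof}

\section{Regularity}
\label{sec:regularity}

It is enough to control the growth of $v$ after a contact.

\begin{lemma}[reduction to the coincidence set]\label{lem:reduction}
Let $\beta\in(0,1]$. Suppose that for each compact $\calK\subset\rn\times(0,\infty)$ there is $M$ such that $v(x_0,t_0+T)\le MT^\beta$ for all $(x_0,t_0)\in\Lambda\cap\calK$ and $0<T\le1/M$. Then $u$ is $C^{1,\beta}$ in time.
\end{lemma}
\begin{proof}
Let $F=v(\cdot,\cdot+T)-v$. By \eqref{eq:sub}, $F\ge-C_0T$ and $P_1F\le(P_{1+T}-P_1)v\le CT\|v\|_{L^\infty}$. Hence $\langle|F(x+\cdot,t)|\rangle=O(T)$ uniformly in $(x,t)$. Inside $\calK$ the function $F-MT^\beta$ is nonpositive on $\Lambda$, and it solves the fractional heat equation off $\Lambda$. A rescaling of Lemma~\ref{lem:bounded} (local boundedness) gives $F\le MT^\beta+O(T)$ on compact subsets of the interior of $\calK$.
\end{proof}

We make some normalizations. We assume $v\not\equiv0$. By adding dummy variables, we assume $n\ge4$. We fix $\calK$ and, after a parabolic dilation, assume $\calK\subset\rn\times[5,\infty)$. We choose a point of $\Lambda\cap\calK$ and move it to the origin. In this section $M$ denotes constants that may depend on $u$ and $\calK$, but not on the point chosen, nor on $T$, $R$, $r$ below. Proposition~\ref{prop:known} gives
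\begin{equation}\label{eq:apriori}
v_0(x)\le M|x|^{1-s},\qquad V(r)\le Mr^{1-s}.
\end{equation}
We also set
\[
(k,a)=\begin{cases}\big(n,\ \frac12\min\{1-s,\,4s-2\}\big),& s\le3/4,\\[2pt]
\big(n-1,\ \frac12\min\{1-s,\,4s-3\}\big),& s>3/4,\end{cases}
\qquad \omega=4s-2-a .
\]
Note that $n-k<\omega<2$ in both cases.

\subsection{Lifetime of the coincidence set}

We first show that the semiconvexity constant degenerates together with $v$.

\begin{lemma}[weighted semiconvexity]\label{lem:semiconvex}
There is $A\ge1$, depending on $u$ and $\calK$, such that for $X\in B_1\times[0,1]$ and $Y\in\rn\times[0,1]$
\begin{equation}\label{eq:semiconvex}
w(Y)\ge w(X)+\nabla_{x,t}w(X)\cdot(Y-X)-A\,v(X)|Y-X|^2 .
\end{equation}
In particular, in the sense of distributions,
\begin{equation}\label{eq:hessianlower}
D^2w_0\ge-M\min\{1,|x|^{1-s}\}\,\mathrm{Id}\quad\text{in }\rn .
\end{equation}
\end{lemma}
\begin{proof}
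Fix $\Xi=(\xi,\tau)=Y-X\neq0$ and let $F=w(\cdot+\Xi)-w-\nabla_{x,t}w\cdot\Xi$. Then $F\ge-M|\Xi|^2$ by semiconvexity, and $F\ge0$ on $\Lambda$. Off $\Lambda$,
\[
(\partial_t+L)F=\lambda(\cdot+\Xi)+f(\cdot+\xi)-f-\nabla f\cdot\xi\ge-M|\Xi|^2 .
\]
By Lemma~\ref{lem:v} (time derivative) and continuity, $\langle v(\cdot,t)\rangle\ge1/M$ for $|t|\le1$. For large $A$ we may therefore apply Lemma~\ref{lem:comparison} (localized comparison), centered at $X$, to $Z=(F/|\Xi|^2+Av)/M$. This is \eqref{eq:semiconvex}. Adding it for $\Xi=\pm(\xi,0)$ and using \eqref{eq:apriori} gives \eqref{eq:hessianlower} in $B_1$. Outside $B_{1/2}$ semiconvexity suffices.
\end{proof}

Let $K\geq1$ be a large universal constant, to be fixed in Proposition~\ref{prop:decay}, with $\kappa:=K^{1-2s}\le1/20$. Choose $r_0\le1/40$ such that
\begin{equation}\label{eq:r0}
64AK^{2s-1}r_0^\gamma\le1 .
\end{equation}
Our task is to bound $v(0,T)$ for $0<T\le r_0^{2s}$, and we may assume $v(0,T)>0$. Write $\nabla w(0,T)=q\,v(0,T)\,e_0$ with $q\ge0$ and $|e_0|=1$. By \eqref{eq:semiconvex},
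\begin{equation}\label{eq:plane}
w(y,t)\ge v(0,T)\big[t-T+q\,e_0\cdot y-A|y|^2-A(t-T)^2\big],\qquad (y,t)\in\rn\times[0,1].
\end{equation}
The argument splits at the scale
\[
R=\min\big\{r_0,\ K\max\{T^{1/2s},\,q^{1/(2s-1)}\}\big\},
\]
which satisfies $T\le R^{2s}$. Above this scale the coincidence set is short-lived, and this makes the normalized mass $\ell(r)=r^{-n-\gamma}\int_{B_r}\lambda_0$ small.

\begin{lemma}[mass of $\lambda$]\label{lem:mass}
Let $R<r_0$ and $r\in[R,r_0]$. There is $t_r\in(0,r^{2s}]$ such that $w(\cdot,t_r)>0$ in $B_{4r}$. Moreover,
\[
\ell(r)\le C\kappa\,(R/r)^{2s-1}m(r)+Mr^{2a}.
\]
\end{lemma}
\begin{proof}
Take $t_r=2T+8qr+32Ar^2$. By the definition of $R$ and \eqref{eq:r0},
\begin{equation}\label{eq:tr}
t_r\le\big(10\kappa(R/r)^{2s-1}+32Ar^\gamma\big)r^{2s}\le r^{2s}.
\end{equation}
In $B_{4r}\times\{t_r\}$ the bracket in \eqref{eq:plane} is at least $t_r/2-At_r^2>0$. Hence $\lambda(\cdot,t_r)=0$ in $B_{4r}$, and there
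\[
\lambda_0=v_0-v(\cdot,t_r)-L\int_0^{t_r}v(\cdot,t)\diff t .
\]
We test with $\zeta=\eta(\cdot/r)$, for which $|L\zeta|\le Cr^{n-2s}p_{r^{2s}}$. By \eqref{eq:sub}, $\ell(r)\le Ct_rr^{-2}(C_0r^{2s}+V(r))$. Now use \eqref{eq:tr} and \eqref{eq:apriori}.
\end{proof}

\subsection{Localization and the averaged Hessian}

In this subsection $0<r\le2r_0$. By \eqref{eq:sub}, $C_0-Lv_0$ is a nonnegative measure, with mass at most $M$ on every unit ball. Let $\nu=\eta\,(C_0-Lv_0)$.

\begin{lemma}[local representation]\label{lem:rep}
We have
\begin{equation}\label{eq:rep}
w_0=I_{2s}(\eta\lambda_0)+I_{4s}\nu+z,\qquad \|z\|_{C^3(B_{1/2})}+\|z\|_{L^1+L^\infty}\le M .
\end{equation}
\end{lemma}
\begin{proof}
Define $z$ by \eqref{eq:rep} and let $g=v_0+I_{2s}\nu$. Both have norm at most $M$ in $L^1+L^\infty$. In $B_1$ we have $Lg=C_0$ and $L(z+\chi)=-g$. Apply interior regularity twice.
\end{proof}

We average with the heavy-tailed operator $S_r=\exp(-r^a(-\Delta)^{a/2})$, whose kernel is comparable to $r^a(r+|y|)^{-n-a}$. Define
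\[
Q(r)=D^2S_rw_0(0),\qquad H(r)=\text{sum of the $k$ smallest eigenvalues of }Q(r).
\]
Thus $H(r)$ is the least trace of $Q(r)$ over subspaces of dimension $k$. The sizes of the terms in \eqref{eq:rep} are measured by
\[
N(r)=r^a\int\frac{\diff\nu(y)}{(r+|y|)^{n-\omega}},\qquad
E(r)=M_1r^a+r^a\int\frac{\eta\lambda_0(y)\diff y}{(r+|y|)^{n+\gamma+a}} .
\]
Here $M_1$ is a constant of type $M$, so large that each of the finitely many terms $Mr^a$ arising in this subsection is at most $E(r)$. Both $N$ and $E$ take comparable values at comparable scales. From \eqref{eq:hessianlower} and $a<1-s$,
\begin{equation}\label{eq:Qlower}
Q(r)\ge-E(r)\,\mathrm{Id}.
\end{equation}

\begin{lemma}[low frequencies]\label{lem:low}
Let $\mathfrak m$ be smooth away from the origin and rapidly decreasing at infinity with all its derivatives. Assume $|D^i\mathfrak m(\xi)|\le C_i|\xi|^{2+a-i}$ for $|\xi|\le1$ and all $i\geq0$. Then, in $B_{2r}$,
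\[
|\mathfrak m(rD)I_{4s}\nu|\le C_{\mathfrak m}r^2N(r),\qquad |\mathfrak m(rD)(w_0-I_{4s}\nu)|\le C_{\mathfrak m}r^2E(r).
\]
\end{lemma}
\begin{proof}
For $\sigma\in\{0,2s,4s\}$, a dyadic decomposition in $\xi$ shows that the kernel of $\mathfrak m(\xi)|\xi|^{-\sigma}$ is $O((1+|y|)^{\sigma-2-a-n})$. The cases $\sigma=4s$ and $\sigma=2s$ bound the two potentials in \eqref{eq:rep}. The kernel for $\sigma=0$ annihilates quadratic polynomials, so Taylor's formula gives $|\mathfrak m(rD)z|\le C_{\mathfrak m}Mr^{2+a}$.
\end{proof}

The following result is where the order $3/4$ appears.

\begin{proposition}[monotonicity]\label{prop:mono}
For almost every $r$,
\[
rH'(r)\ge cN(r)-CE(r).
\]
The same holds with $\tr Q$ in place of $H$.
\end{proposition}
\begin{proof}
We have $rQ'(r)=-ar^aD^2(-\Delta)^{a/2}S_rw_0(0)$. Lemma~\ref{lem:low} (low frequencies), with $\mathfrak m=\xi\otimes\xi\,|\xi|^ae^{-|\xi|^a}$, gives
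\[
rQ'(r)=ar^aS_r(\mathcal G*\nu)(0)+O(E(r)),
\]
where $\mathcal G$ is the kernel of $-D^2I_{\omega+2}$, namely
\[
\mathcal G(y)=c\,|y|^{\omega-n}\Big(\mathrm{Id}-(n-\omega)\frac{y\otimes y}{|y|^2}\Big).
\]
Its trace over a subspace of dimension at least $k$ is no less than $c(k-n+\omega)|y|^{\omega-n}$, and $k-n+\omega>0$. Also $S_r|\cdot|^{\omega-n}\ge c(r+|\cdot|)^{\omega-n}$. So the inequality holds for the trace over each such subspace, and hence for the minimum of these traces.
\end{proof}

Let $\phi$ be a radial Schwartz function with $\hat\phi=1$ near the origin, let $\phi_r=r^{-n}\phi(\cdot/r)$, and write $g^\sharp=g-\phi_r*g$. Apply Lemma~\ref{lem:low} with $\mathfrak m=\xi\otimes\xi\otimes\xi\,\hat\phi$ and with $\mathfrak m=\xi\otimes\xi\,(\hat\phi-e^{-|\xi|^a})$. It yields an affine function $\mathfrak a$ with
\begin{equation}\label{eq:expansion}
\big|w_0(x)-w_0^\sharp(x)-\mathfrak a(x)-\tfrac12Q(r)x\cdot x\big|\le Cr^2(N+E)(r),\qquad x\in B_{2r}.
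\end{equation}
For $\sigma\in\{2s,4s\}$ we have $(I_\sigma g)^\sharp=J^\sigma_r*g$, where $J_r^\sigma=r^{\sigma-n}J^\sigma(\cdot/r)$ and $J^\sigma$ has symbol $(1-\hat\phi)|\xi|^{-\sigma}$. This kernel decays rapidly and differs from the Riesz kernel by a bounded function. Therefore, for every $i\ge0$,
\begin{equation}\label{eq:J}
-C_i(1+|y|)^{-i}\le J^\sigma(y)\le C_i|y|^{\sigma-n}(1+|y|)^{-i}.
\end{equation}
Finally, let $U(t)=P_tv_0(0)$. Then $U'(t)=P_t(-Lv_0)(0)\le P_t\nu(0)+M$ for $t\le1$. By \eqref{eq:heat}, this gives
\begin{equation}\label{eq:Uprime}
tU'(t)\le Cr^\gamma(N+E)(r),\qquad r^{2s}\le t\le3r^{2s}.
\end{equation}

\begin{lemma}[$H$ controls $m$]\label{lem:trace}
For $r\le r_0$ we have $m(r)\le C\,H(2r)+C\,E(r)$.
\end{lemma}
\begin{proof}
Let $|e|=1$, and let $\sigma_r$ be the uniform probability measure on the flat disc $B_r\cap e^\perp$. We estimate $\int w_0\diff\sigma_r$ from both sides.
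\begin{enumerate}[$\bullet$]
\item \emph{From above.} As $2s>1$, the kernels $J^{2s}$ and $J^{4s}$ are uniformly integrable on hyperplanes. Also $|z^\sharp|\le Mr^3$ in $B_r$. So \eqref{eq:rep} and \eqref{eq:J} give
\[
\int w_0^\sharp\diff\sigma_r\le Cr^2(N+E),\qquad w_0^\sharp(0)\ge-Cr^2(N+E).
\]
Since $w_0(0)=0$, it follows from \eqref{eq:expansion} that
\[
\int w_0\diff\sigma_r\le \frac{r^2}{2(n+1)}\tr_{e^\perp}Q(r)+Cr^2(N+E).
\]
\item \emph{From below.} Let $t=r^{2s}$ and $W=w_0-w(\cdot,-t)$, so that $0\le W\le w_0$. By \eqref{eq:sub}, $\varrho:=C_0t-LW\ge0$, and hence $W\ge P_tW-\int_0^tP_\tau\varrho\diff\tau$. We have $P_\tau\sigma_r\le Cr^{1-n}\tau^{-1/2s}$ everywhere, and $P_\tau\sigma_r\le Cp_t$ outside $B_{2r}$ for $\tau\le t$. Thus $\int_0^tP_\tau\sigma_r\diff\tau\le Ctp_t\le C\int_{2t}^{3t}p_\tau\diff\tau$. Since also $P_t\sigma_r\ge cp_{2t}$,
\[
\int w_0\diff\sigma_r\ge cP_{2t}W(0)-C\big(P_{3t}W(0)-P_{2t}W(0)+C_0t^2\big).
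\]
By \eqref{eq:sub}, $P_{3t}W(0)\le tU(3t)+C_0t^2$ and $P_{2t}W(0)\ge\int_0^tU(2t-\tau)\diff\tau\ge tU(t)-C_0t^2$. With \eqref{eq:Uprime} we arrive at
\[
\int w_0\diff\sigma_r\ge cr^2m(r)-Cr^2(N+E).
\]
\end{enumerate}
We minimize over $e$, using \eqref{eq:Qlower} if $k=n$, and get $m(r)\le CH(r)+C(N+E)(r)$. Integrating Proposition~\ref{prop:mono} (monotonicity) over $[r,2r]$ gives $H(r)+cN(r)\le H(2r)+CE(r)$. The claim follows, because $H(r)\ge-nE(r)$.
\end{proof}

\begin{lemma}[alternative]\label{lem:alternative}
Let $s\ne3/4$ and $R<r_0$. There are universal $\theta,c_2\in(0,1)$ such that, for each $r\in[R,r_0]$,
\[
m(\theta r)\ge2m(r)\qquad\text{or}\qquad H(\theta r)\le(1-c_2)H(r)+CE(r).
\]
\end{lemma}
\begin{proof}
We first claim that $|w_0^\sharp|\le Cr^2(m+E)(r)$ in $B_{2r}$. With $t_r$ from Lemma~\ref{lem:mass} (mass of $\lambda$),
\[
w_0^\sharp=J_r^{2s}*(\lambda-v)(\cdot,t_r)-\int_0^{t_r}v^\sharp(\cdot,t)\diff t-\chi^\sharp .
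\]
The terms with $v$ are bounded by \eqref{eq:Vsup}, and $|\chi^\sharp|\le Mr^3$. The function $\lambda(\cdot,t_r)$ lies between $0$ and $\lambda_0$ and vanishes in $B_{4r}$. By \eqref{eq:J}, it contributes at most $Cr^2E(r)$. This proves the claim.

Let $(y,t)\in\Lambda\cap\calC_r$. By \eqref{eq:Vsup},
\[
w_0(y)+w_0(0)-2w_0(y/2)\le w_0(y)=\int_t^0v(y,\tau)\diff\tau\le Cr^2(m+E).
\]
Together with \eqref{eq:expansion} and the claim, this yields $Q(r)y\cdot y\le Cr^2(m+N+E)$. Put $j=n-k+1$. The $j$ largest eigenvalues of $Q(r)$ are at least $H(r)/k$. If $y'$ is the projection of $y$ onto the span of their eigenvectors, \eqref{eq:Qlower} gives
\begin{equation}\label{eq:thinness}
H(r)|y'|^2\le Cr^2(m+N+E)(r).
\end{equation}

Since $s\ne3/4$, we have $b_j<\gamma$. Fix $\theta$ with $c_1\theta^{b_j-\gamma}\ge2$ and $\theta^\gamma\le1/4$, and suppose that $m(\theta r)<2m(r)$. By Lemma~\ref{lem:thin} (thin coincidence sets), some point of $\Lambda\cap\calC_r$ has $|y'|>\theta r/4$. So \eqref{eq:thinness} gives $H\le C(m+N+E)$ at $r$. Moreover $V(\theta r)\le V(r)/2$, so \eqref{eq:Uprime} gives $m\le C(N+E)$ at $r$. Consequently $N(r)\ge cH(r)-E(r)$. It remains to insert this in $H(\theta r)\le H(r)-cN(r)+CE(r)$, which follows from Proposition~\ref{prop:mono} (monotonicity).
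\end{proof}

\subsection{Large scales}

\begin{proposition}[decay down to scale $R$]\label{prop:decay}
There are universal $K$ and $\delta\in[0,a/2]$, with $\delta>0$ if $s\ne3/4$, such that
\[
m(r)+\ell(r)\le Mr^\delta,\qquad H(r)\le Mr^\delta,\qquad \tr Q(r)\le M\qquad\forall\,r\in[R,r_0].
\]
In particular,
\begin{equation}\label{eq:first}
v(0,T)\le MR^{\gamma+\delta}.
\end{equation}
\end{proposition}
\begin{proof}
Estimate \eqref{eq:first} follows from the bound for $m$ and \eqref{eq:Vsup}. The case $R=r_0$ is trivial, so let $R<r_0$. For $\delta\in[0,a/2]$ set $Y_\delta=\sup_{[R,r_0]}r^{-\delta}m(r)<\infty$. We have $E(r)\le Mr^a+Cr^a\int_r^{r_0}\ell(\rho)\rho^{-1-a}\diff\rho$. Thus Lemma~\ref{lem:mass} (mass of $\lambda$) gives
\begin{equation}\label{eq:E}
E(r)\le Mr^a+C\kappa Y_\delta\,(R/r)^{2s-1}r^\delta,\qquad r\in[R,r_0].
\end{equation}
Note that $\delta\le(2s-1)/2$, and that no constant $C$ in this proof depends on $K$.
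\begin{enumerate}[$\bullet$]
\item \emph{Boundedness.} By \eqref{eq:E} and Proposition~\ref{prop:mono} (monotonicity), both $H$ and $\tr Q$ are at most $M+C\kappa Y_0$ on $[R,2r_0]$. Lemma~\ref{lem:trace} ($H$ controls $m$) gives $Y_0\le M+C\kappa Y_0$. For large $K$ we obtain $Y_0\le M$, which proves the proposition with $\delta=0$.

\item \emph{Decay for $s\ne3/4$.} Let $r_i=\theta^ir_0$ and fix $l$ with $r_l\ge R$. Call $i<l$ \emph{active} if $m(r_{i+1})<2m(r_i)$, and let $l'$ be the number of active indices. By \eqref{eq:Vdoubling}, we always have $m(r_{i+1})\ge c_3m(r_i)$ with a universal $c_3<1$. Also $m(r_0)\ge1/M$. Hence
\[
M\ge m(r_l)\ge2^{\,l-l'}c_3^{\,l'}/M .
\]
So $l'\ge2\vartheta l-M$, where $2\vartheta=\log2/\log(2/c_3)$. At least $\vartheta l-M$ active indices are therefore larger than $i_0=\lfloor\vartheta l\rfloor$.

At every step $H(r_{i+1})\le H(r_i)+CE(r_i)$, and at active steps Lemma~\ref{lem:alternative} (alternative) supplies the factor $1-c_2$. Starting from $H(r_{i_0})\le M$ and using \eqref{eq:E},
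\[
H(r_l)\le M(1-c_2)^{\vartheta l}+C\sum_{i_0\le i<l}E(r_i)\le M(1-c_2)^{\vartheta l}+M\theta^{a\vartheta l}+C\kappa Y_\delta r_l^\delta .
\]
Choose $\delta\in(0,a/2]$ with $\theta^\delta\ge\max\{(1-c_2)^\vartheta,\theta^{a\vartheta}\}$. Using monotonicity between consecutive $r_i$, we get $H(r)\le(M+C\kappa Y_\delta)r^\delta$ on $[R,2r_0]$. Lemma~\ref{lem:trace} now gives $Y_\delta\le M+C\kappa Y_\delta$, and so $Y_\delta\le M$ for large $K$.
\end{enumerate}
In both cases the bound for $\ell$ follows from Lemma~\ref{lem:mass}.
\end{proof}

\subsection{Small scales}

Estimate \eqref{eq:first} is wasteful when $T\ll R^{2s}$. In that regime \eqref{eq:plane} provides a large ball, free of contact, that passes close to the origin. Put $\delta'=\delta$ if $s\le3/4$, and $\delta'=0$ otherwise. Proposition~\ref{prop:decay} then gives $\tr Q(R)\le MR^{\delta'}$.

\begin{proposition}[growth below scale $R$]\label{prop:small}
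We have $v(0,T)\le MR^{\gamma+\delta'}(T/R^{2s})^s$.
\end{proposition}
\begin{proof}
Let $q_0=(R/K)^{2s-1}$ and $d=T/q_0$. If $d\ge R/(10K)$, then $T\ge cR^{2s}$ and \eqref{eq:first} suffices. Otherwise $KT^{1/2s}<R$, and so $q\ge q_0$. By \eqref{eq:plane} and \eqref{eq:r0},
\[
w_0(y)\ge v(0,T)\,q_0\big[e_0\cdot y-2d-|y|^2/(8R)\big]\qquad\text{if }e_0\cdot y\ge0 .
\]
Therefore
\begin{equation}\label{eq:balls}
w_0>0\ \text{ in }B^*=B_{4R-4d}(4Re_0),\qquad w_0\ge Tv(0,T)\ \text{ in }B_d(5de_0).
\end{equation}

We localize at scale $R$. Let $g=Lu_0=\lambda_0-v_0$, so that $g_+=\lambda_0$ and $L'g=-\Delta u_0$. By Proposition~\ref{prop:decay} (decay down to scale $R$) and the boundedness of $g$,
\begin{equation}\label{eq:gmass}
\int_{B_\rho}|g|\le M\rho^{n+\gamma+\delta'}\qquad\forall\,\rho\ge R .
\end{equation}
With $\zeta=\eta(\cdot/4R)$, identity \eqref{eq:localization} reads
\begin{equation}\label{eq:Theta}
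L'(\zeta g)=-\Delta w_0+\Theta\ \text{ in }B_{3R},\qquad \Theta=-\Delta\chi-L'((1-\zeta)g).
\end{equation}
By \eqref{eq:gmass}, $|\nabla\Theta|\le MR^{\delta'-1}$ in $B_{3R}$. Test \eqref{eq:Theta} with $R^{-n}\eta(\cdot/R)$. The left hand side contributes $O(MR^{\delta'})$ by \eqref{eq:gmass}. The test function is dominated by a multiple of the kernel of $S_R$, so by \eqref{eq:hessianlower} its pairing with $\Delta w_0$ is at most $C\tr Q(R)+MR^a$. It follows that
\[
\Theta\le MR^{\delta'},\qquad L'(\zeta g)\le MR^{\delta'}\qquad\text{in }B_{3R},
\]
where the second bound uses \eqref{eq:hessianlower} again. Since $g\le0$ in $B^*$, a rescaling of Lemma~\ref{lem:ball} (exterior ball) gives
\begin{equation}\label{eq:lambdagrowth}
\lambda_0(y)\le MR^{1-s+\delta'}(d+|y|)^{1-s},\qquad y\in B_R .
\end{equation}

Next, \eqref{eq:sub} and \eqref{eq:Vsup} show that in $B_{3R}$
\[
\zeta v_0-P_t(\zeta v_0)\le\min\big\{C_0t+CtR^{-2s}V(R),\ v_0\big\}\le MR^{\gamma+\delta'}\min\{tR^{-2s},1\}.
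\]
Since $1-s<s$, we have $L'=c\int_0^\infty(\mathrm{Id}-P_t)\,t^{-1/s}\diff t$. Hence $L'(\zeta v_0)\le MR^{\delta'}$ in $B_{3R}$, and \eqref{eq:Theta} becomes
\begin{equation}\label{eq:Lapw}
\Delta w_0\le MR^{\delta'}-L'(\zeta\lambda_0)\qquad\text{in }B_{3R}.
\end{equation}
Let $G$ be the Newtonian potential of the Dirac mass at the origin minus the uniform probability measure on $B_{6d}$. Then $G\ge0$, $G$ vanishes outside $B_{6d}$, and $\int G=Cd^2$. Moreover $L'G$ is $I_{2s}$ of the same signed measure, so $|L'G(y)|\le C|y|^{2s-n}(1+|y|/d)^{-2}$. We test \eqref{eq:Lapw} with mollifications of $G$ and pass to the limit. Using $w_0(0)=0$, \eqref{eq:lambdagrowth} and \eqref{eq:gmass},
\[
\frac1{|B_{6d}|}\int_{B_{6d}}w_0\le MR^{\delta'}d^2+\int|L'G|\,\zeta\lambda_0\le MR^{1-s+\delta'}d^{1+s}.
\]
By \eqref{eq:balls} the left hand side is at least $cTv(0,T)$. Substituting $d=K^{2s-1}TR^{1-2s}$ ends the proof.
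\end{proof}

\subsection{Regularity in time}

We now combine the two ranges of scales.

\begin{theorem}[regularity in time]\label{thm:main}
Let $n\ge1$ and $s\in(1/2,1)$. There is $\delta_*=\delta_*(n,s)\ge0$, positive if $s\ne3/4$, such that for every $\chi\in C^4_b(\rn)$ the solution of \eqref{eq:obstacle} is $C^{1,\beta}$ in time with
\[
\beta=\min\Big\{s,\ \frac1s-1+\delta_*\Big\}.
\]
Moreover, there is $s_n>s_*$ such that $\beta=s$ for all $s\in(1/2,s_n]$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:reduction} (reduction to the coincidence set) we need $v(0,T)\le MT^\beta$. Recall that $T\le R^{2s}\le1$ and $\gamma/2s=1/s-1$.
\begin{enumerate}[$\bullet$]
\item $s\le3/4$: Proposition~\ref{prop:small} (growth below scale $R$) gives the bound with $\beta=\min\{s,(\gamma+\delta)/2s\}$.
\item $s>3/4$: Here $\gamma<2s^2$, so $\sigma=(\gamma+\delta)/(2s^2+\delta)$ lies in $(\gamma/2s^2,1)$. Take the geometric mean of \eqref{eq:first} and Proposition~\ref{prop:small}, with weights $1-\sigma$ and $\sigma$. The powers of $R$ cancel, and we obtain $\beta=s\sigma>1/s-1$.
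\end{enumerate}
All universal constants above, and hence $\delta$, can be chosen uniformly for $s$ in compact subsets of $(1/2,3/4)$. Since $1/s_*-1=s_*$, the last assertion follows.
\end{proof}

\section{Sharpness}
\label{sec:sharp}

In this section $n\ge1$ is again the dimension of the original problem. We set $b=2s-1$ if $n=1$, and $b=0$ if $n\ge2$. Once a point of $\Lambda$ has been moved to the origin, we write
\[
\mu=\sup_{\rn\times[-2,\infty)}v,\qquad \overline m(r)=r^{-\gamma}\sup_{\calC_r}v,\qquad \Sigma(r)=\int_r^1\overline m(\rho)\frac{\diff\rho}\rho .
\]

\begin{lemma}[upper barrier]\label{lem:oned}
We have $v(x,t)\le C\mu|x|^b$ for $t\in[-1,0]$. Hence $\overline m(r)\le C\mu r^{b-\gamma}$ for $r\le1$.
\end{lemma}
\begin{proof}
Only $n=1$ needs a proof. The function $\Psi=\min\{|x|^{2s-1},3\}$ satisfies $L\Psi\ge0$ in $B_2\setminus\{0\}$, and $v(0,t)=0$ for $t\le0$. Apply Lemma~\ref{lem:comparison} (localized comparison), centered at $(0,t)$, to $C\Psi-v/\mu$.
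\end{proof}

\subsection{A family of obstacles}

The examples have a smooth local maximum slightly below the global one, from which the solution detaches very slowly. For $\alpha\in[0,1]$, let $\chi^\alpha$ be the $10\mathbb Z^n$-periodic function that equals
\[
-(\alpha+|x|^2)\,\eta(x/2)\qquad\text{in }\mathbb T=[-5,5]^n .
\]
These obstacles are bounded in every $C^i$ uniformly in $\alpha$, so $C_0$ is now universal. The solution $u=u^\alpha$ is periodic, and $\chi^\alpha\le u^\alpha\le u^0\le0$.

\begin{lemma}[last contact]\label{lem:last}
For small $\alpha>0$ there is a last time $t_\alpha$ at which contact occurs in $\overline{B_2}$, and $t_\alpha\to\infty$ as $\alpha\to0$. Move a point of last contact to the origin. Then $\lambda_0=0$ and $D^2\chi=-2\,\mathrm{Id}$ in $B_1$, $\mu>0$, and
\begin{equation}\label{eq:last}
\|u_0\|_{L^\infty}+\mu\le Ce^{-ct_\alpha},\qquad V(1)\ge c\mu,\qquad v(0,r^{2s})\ge V(r)-C\mu r^{2s}.
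\end{equation}
\end{lemma}
\begin{proof}
Let $\psi$ be smooth, periodic and nonconstant, with $1\le\psi\le2$ and $\psi=2$ in $B_4$. Then $L\psi\ge c\psi$ in $B_4$. The function $-u$ is a subsolution of $\partial_t+L$ and vanishes in $\mathbb T\setminus B_4$. By comparison, $|u|\le Ce^{-ct}$. Since $\chi^\alpha\le-\alpha$ in $\overline{B_2}$, contact there ends in finite time.

Fix $\tau>0$ and suppose that there is no contact in $\overline{B_2}$ after time $\tau$. By Lemma~\ref{lem:v} (time derivative), $u^0(\cdot,\tau+1)\not\equiv0$, and we have $-u^\alpha\ge-u^0(\cdot,\tau+1)$ up to time $\tau+1$. Lemma~\ref{lem:comparison}, applied to $-A_\tau u^\alpha-1$, gives $-u^\alpha(0,\tau+1)\ge1/A_\tau$ with $A_\tau$ independent of $\alpha$. But $-u^\alpha(0,\cdot)\le\alpha$. Hence $t_\alpha\to\infty$.

A point $x_\alpha$ of last contact satisfies $|x_\alpha|^2\le Ce^{-ct_\alpha}$. So, after the translation, $D^2\chi=-2\,\mathrm{Id}$ in $B_1$, and $\lambda=0$ in $B_1\times[0,\infty)$ by continuity. Also $\mu>0$ by Lemma~\ref{lem:v}. From \eqref{eq:sub} and periodicity,
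\[
\mu\le C\int_{-4}^{-3}\int_{\mathbb T}v\le Ce^{-ct_\alpha}.
\]
Let $\zeta\ge0$ be a fixed smooth periodic bump supported where $\chi^0\le-1/2$. For small $\alpha$ there is no contact on its support when $t\ge-4$. As in Lemma~\ref{lem:v}, $L\zeta\le C\zeta-c$, so that
\[
\frac{\diff}{\diff t}\int_{\mathbb T}v\zeta\ge-C\int_{\mathbb T}v\zeta+c\int_{\mathbb T}v .
\]
Therefore $V(1)\ge c\int_{\mathbb T}v_0\zeta\ge c\mu$. Finally, $P_tv_0-v(\cdot,t)$ is at most $\mu$, vanishes at $t=0$, and solves the fractional heat equation in $B_1\times(0,\infty)$. It is thus bounded by $\mu(1-\eta(2x)+Ct)$, which gives the last inequality.
\end{proof}

\begin{lemma}[size of the coincidence set]\label{lem:size}
For small $\alpha$, $r\le1/16$ and $(y,t)\in\Lambda\cap\calC_r$ with $y\neq0$,
\[
\big(\tfrac12-C\,\Sigma(|y|)\big)|y|^2\le r^2\,\overline m(r).
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be the fundamental solution of $L$, a multiple of $|x|^{2s-n}$, and let $g=\Gamma*(\eta(2\cdot)v_0)$. Since $Lu_0=-v_0$ in $B_1$, we have $L(u_0+g)=0$ in $B_{1/2}$. Hence $|D^2(u_0+g)|\le C(\|u_0\|_{L^\infty}+\mu)\le1$ in $B_{1/4}$. Splitting the integral that defines $g$ at the radius $2|y|$, we find
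\[
|g(y)-g(0)-\nabla g(0)\cdot y|\le C|y|^{2s}\sup_{B_{2|y|}}v_0+C|y|^2\int_{2|y|}^1\sup_{B_\rho}v_0\,\frac{\diff\rho}{\rho^{1+\gamma}}\le C|y|^2\Sigma(|y|).
\]
Now $w_0$ and $\nabla w_0$ vanish at the origin, and $D^2\chi=-2\,\mathrm{Id}$. So $w_0(y)\ge(\frac12-C\Sigma(|y|))|y|^2$. On the other hand, $w_0(y)=\int_t^0v(y,\tau)\diff\tau\le r^2\overline m(r)$.
\end{proof}

\subsection{The order $s=3/4$}

When $n=1$ and $s>3/4$, Lemma~\ref{lem:oned} gives $\Sigma(0)\le C\mu$. When $s=3/4$ it only shows that $\overline m$ is bounded. Summability comes from the fact that $\lambda$ cannot concentrate at a point. To use this we need the heat kernel $p^*_t$ of $L$ in $\R\setminus\{0\}$, with zero Dirichlet condition at the origin. According to \cite{BGR}, for $s>1/2$,
\begin{equation}\label{eq:killed}
p^*_t(x,y)\approx\min\{1,|x|t^{-1/2s}\}^{2s-1}\min\{1,|y|t^{-1/2s}\}^{2s-1}p_t(x-y).
\end{equation}

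\begin{proposition}[summability]\label{prop:critical}
Let $n=1$ and $s\ge3/4$. In the setting of Lemma~\ref{lem:last}, $\Sigma(0)\le C\mu^{1/2}$.
\end{proposition}
\begin{proof}
We may take $s=3/4$, so that $\gamma=2s-1=1/2$. We first show that
\begin{equation}\label{eq:lambdasup}
\lambda(y,-t)\le Ct^{1/3}\qquad\text{for }|y|\le r:=t^{2/3},\quad 0<t\le1/4 .
\end{equation}
Let $P'=e^{-r^\gamma L'}$ and $W=u_0-u(\cdot,-t)$. Since $L'Lu=-\Delta u\le C_0$, we have
\[
Lu(\cdot,-t)\le P'\lambda(\cdot,-t)+C_0r^\gamma,\qquad \lambda(\cdot,-t)=\lambda_0+\big(v(\cdot,-t)-v_0\big)-LW .
\]
As $\lambda_0$ is bounded and vanishes in $B_1$, $P'\lambda_0(y)\le Cr^\gamma$. The middle term is at most $C_0t$. The kernel of $P'L$ is $O((r+|x|)^{-1-2s})$, and $0\le W\le Ct|x|^{1/2}$ by Lemma~\ref{lem:oned} (upper barrier). So $|P'LW(y)|\le Ct/r$. Since $\lambda=(Lu)_+$, we obtain \eqref{eq:lambdasup}.

Let $\Phi(t)=P_t[v(\cdot,-t)](0)$, which is nondecreasing and tends to zero as $t\to0$. With $\tau_i=2^{-i}$, set
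\[
\Phi_i=\tau_i^{-1/3}\Phi(\tau_i),\qquad \pi_i=\tau_i^{-1/3}\big(\Phi(\tau_i)-\Phi(\tau_{i+1})\big).
\]
Then $\pi_i\le\Phi_i\le C\mu$ and $\Phi_l=\sum_{i\ge l}2^{-(i-l)/3}\pi_i$. We claim that
\begin{equation}\label{eq:hardy}
\sum_{i\ge l}\pi_i^{3/2}\le C\Phi_l\qquad\forall\,l\ge3 .
\end{equation}
It suffices to prove this for finite sums, with $v$ replaced by $v_h=(u-u(\cdot,\cdot-h))/h$ and $h$ below all the $\tau_i$ involved, and then to let $h\to0$. We have $(\partial_t+L)v_h=-g_h$, where $g_h=(\lambda(\cdot,\cdot-h)-\lambda)/h\ge0$, and $v_h(0,t)=0$ for $t\le0$. Duhamel's formula gives
\[
\pi_i=\tau_i^{-1/3}\int_{\tau_{i+1}}^{\tau_i}\int_\R p_\tau(y)\,g_h(y,-\tau)\diff y\diff\tau .
\]
The time integral of $g_h(y,\cdot)$ here is at most $\lambda(y,-2\tau_i)$. By \eqref{eq:lambdasup}, the region $|y|\le\sigma\tau_i^{2/3}$, with $\sigma\le1$, contributes at most $C\sigma$. Taking $\sigma=c\pi_i$, we see that at least half of $\pi_i$ comes from $|y|>c\pi_i\tau_i^{2/3}$. Next, Duhamel's formula in $\R\setminus\{0\}$ and $v_h(x,0)\ge0$ give
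\[
\int_0^{\tau_l}\int_\R p_\tau^*(x,y)g_h(y,-\tau)\diff y\diff\tau\le\int_\R p_{\tau_l}^*(x,y)v_h(y,-\tau_l)\diff y .
\]
We divide by $|x|^{1/2}$ and let $x\to0$. By \eqref{eq:killed} and Fatou's lemma,
\[
\int_0^{\tau_l}\int_\R\tau^{-1/3}\min\{1,|y|\tau^{-2/3}\}^{1/2}\,p_\tau(y)\,g_h(y,-\tau)\diff y\diff\tau\le C\Phi_l .
\]
The interval $(\tau_{i+1},\tau_i)$ contributes at least $c\pi_i^{3/2}$ to the left hand side. This proves \eqref{eq:hardy}.

By Jensen's inequality and \eqref{eq:hardy}, $X_l:=\sum_{i\ge l}\Phi_i^{3/2}\le C\Phi_l$. Consequently
\[
\sum_{l\ge3}\Phi_l\le C\sum_{l\ge3}(X_l-X_{l+1})X_l^{-1/2}\le CX_3^{1/2}\le C\mu^{1/2}.
\]
Finally, \eqref{eq:sub} and \eqref{eq:heat} give $\sup_{\calC_r}v\le C\Phi(2r^{2s})$. Hence $\Sigma(0)\le C\mu+C\sum_{l\ge3}\Phi_l$.
\end{proof}

\subsection{Optimal exponents}

\begin{theorem}[sharp exponents]\label{thm:sharp}
Let $s\in[3/4,1)$ and $\beta_1=1-1/(2s)$.
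\begin{enumerate}[\rm(i)]
\item If $n=1$, or if $s=3/4$, the solution of \eqref{eq:obstacle} is $C^{1,\beta_1}$ in time for every $\chi\in C^4_b(\rn)$.
\item For every $n\ge1$ there is a smooth periodic obstacle whose solution is not $C^{1,\beta}$ in time for any $\beta>\beta_1$.
\end{enumerate}
\end{theorem}
\begin{proof}
For $s=3/4$, part (i) is Theorem~\ref{thm:main} (regularity in time). For $n=1$, Lemma~\ref{lem:oned} (upper barrier) gives $v(0,T)\le P_Tv_0(0)\le C\mu T^{\beta_1}$ at contact points, and Lemma~\ref{lem:reduction} applies.

In (ii) it is enough to consider $n=1$ and add dummy variables. By Proposition~\ref{prop:critical} (summability), we can fix $\alpha$ so small that Lemma~\ref{lem:size} (size of the coincidence set) gives $|y|^2\le4r^2\overline m(r)$ on $\Lambda\cap\calC_r$. Moreover $\overline m(r)\le C\int_r^{2r}\overline m\diff\rho/\rho\to0$ as $r\to0$.

Let $\eps\in(0,1)$, and choose $\theta$ with $\theta^\eps\le c_1$. Lemma~\ref{lem:thin} (thin coincidence sets) yields $V(\theta r)\ge\theta^{2s-1+\eps}V(r)$ for all small $r$. By \eqref{eq:last}, $v(0,r^{2s})\ge c_\eps r^{2s-1+\eps}$ along a sequence $r\to0$, with $c_\eps>0$. Since $v(0,0)=0$ and $\eps$ is arbitrary, (ii) follows.
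\end{proof}

The same obstacles show that the gain in Theorem~\ref{thm:main} cannot be uniform.

\begin{theorem}[no a priori estimate beyond $1/s$]\label{thm:noestimate}
Let $s\in(1/2,1)$, assume $n\ge2$ or $s<3/4$, and let $1/s-1<\beta\le1$. There are smooth periodic obstacles $\chi_l$ and points $x_l$ such that $\|\chi_l\|_{C^i(\rn)}\to0$ for every $i$, while the solutions satisfy
\[
|\partial_tu_l(x_l,\cdot)|_{C^{0,\beta}([1,2])}\to\infty .
\]
\end{theorem}
\begin{proof}
The assumption means that $b<\gamma$. So Lemma~\ref{lem:oned} gives $\overline m(r)+\Sigma(r)\le C\mu r^{b-\gamma}$. Fix $\eps>0$ with $\gamma+\eps<2s\beta$, and $\theta$ with $\theta^\eps\le c_1$. Constants may now depend on these choices.

By Lemma~\ref{lem:size} (size of the coincidence set), there is $c_4>0$ such that $|y|\le\theta r/4$ on $\Lambda\cap\calC_r$ whenever $r\le1/16$ and $\mu r^{b-\gamma}\le c_4$. For such $r$, Lemma~\ref{lem:thin} (thin coincidence sets) gives $V(\theta r)\ge\theta^{b+\eps}V(r)$. Let $\alpha$ be small, and let $r$ be the smallest of the numbers $\theta^i/16$ with $\mu r^{b-\gamma}\le c_4$. Then $r^{\gamma-b}\approx\mu$. By \eqref{eq:last} and \eqref{eq:Vdoubling},
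\[
v(0,r^{2s})\ge c\mu r^{b+\eps}-C\mu r^{2s}\ge cr^{\gamma+\eps}.
\]
Since $v(0,0)=0$ and $\mu\le Ce^{-ct_\alpha}$, in the original coordinates we have
\[
|\partial_tu^\alpha(x_\alpha,\cdot)|_{C^{0,\beta}([t_\alpha,t_\alpha+1])}\ge cr^{\gamma+\eps-2s\beta}\ge ce^{2c_5t_\alpha}
\]
for some $c_5>0$. Now $e^{-c_5t_\alpha}u^\alpha(t_\alpha^{1/2s}x,t_\alpha t)$ solves \eqref{eq:obstacle} with the obstacle $e^{-c_5t_\alpha}\chi^\alpha(t_\alpha^{1/2s}x)$. The dilation changes the norms only by powers of $t_\alpha$. Letting $\alpha\to0$ proves the theorem.
\end{proof}

\begin{remark}[compact support]
The obstacles in Theorem~\ref{thm:noestimate} may be replaced by compactly supported ones. Indeed, by comparison, multiplying $\chi$ by $\eta(\cdot/2\rho)$ changes the solution by at most $C\|\chi\|_{L^\infty}(1-\eta(x/\rho)+Ct\rho^{-2s})$. This tends to zero locally uniformly as $\rho\to\infty$, and the seminorm is lower semicontinuous under such limits.
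\end{remark}

\end{document}
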